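\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\QED}{\ {\bf Q.E.D.}\par\medskip}

\title{{\bf PLURICANONICAL SYSTEMS AND FIBRATIONS: OPTIMAL BOUNDS INDEPENDENT OF THE DIMENSION}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a variety of general type whose $m$-canonical map is not birational for some $m\geq 2$ has a rational fibration whose general fiber $F$ has dimension $d\geq 1$ and satisfies
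\[
\vol(F)<2\cdot 4^{d}\,d!\,(1+\log d)^{2d}.
\]
The bound does not involve the dimension of the variety. We also determine the possible growth of such bounds. A logarithmically convex sequence $B_d$ can serve as a bound, up to a factor $C^d$, if and only if $\sum B_d^{-1/d}<\infty$. The main step is a sharp criterion for nonvanishing and birationality of adjoint systems in terms of the degrees of fibers. MSC 14E05, 14C20
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of general type. For all large $m$ the system $|mK_X|$ is birational, that is, $\Phi_{|mK_X|}$ maps $X$ birationally onto its image. This paper concerns what happens for small $m$.

\medskip
\noindent{\bf Problem.} Suppose that $m\geq 2$ and that $|mK_X|$ is not birational. Find a fiber space structure on $X$ whose fibers are as small as possible.
\medskip

For curves the only case is $m=2$ in genus two. For surfaces Bombieri \cite{bo} proved that $m\leq 4$ and that, outside a bounded family, $X$ carries a pencil of curves of genus two. In general $m$ is bounded in terms of $\dim X$ (\cite{hm,ta,ts2}).

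By a {\bf fibration} we mean a dominant rational map with irreducible general fiber. The base may be a point. The letter $F$ denotes a general fiber, $d$ its dimension, and $\vol(F)$ the canonical volume of a smooth projective model of $F$. Tsuji gave the following answer to the problem.

\begin{theorem}{\rm (\cite[Theorem 1.3]{ts})}
Let $n=\dim X$ and $C_n=\lceil\sum_{\ell=1}^n 2^{1/\ell}\ell\rceil+1$. If $|mK_X|$ fails to be birational for some $m\geq C_n$, then $X$ has a fibration with $d\geq1$ such that some $|\alpha K_X|$ maps $F$ birationally onto a variety of degree at most $C_n^{d^2}d^d$.
\end{theorem}

Fibrations with fibers of bounded volume were later constructed by Chen and Jiang \cite{cj}, Lacini \cite{lac} and Wang \cite{w}; the last paper repairs a gap in the first. These bounds also grow with $n$, even when $F$ is a curve. For instance the proof in \cite{w} gives $\vol(F)\leq M_d^{\,d}$ with $M_d>3\cdot2^{n+1}n^2$.

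Our aim is to remove $n$ from the bounds and to find their optimal growth in $d$. Let $V$ be the canonical model of $X$ (\cite{bchm}). We identify $F$ with its closure in $V$ and put $\mu(F)=K_V^d\cdot F$. The basic result allows a different bound in each dimension.

\begin{theorem}\label{main}
Let $X$ be a smooth projective $n$-fold of general type. Let $0<\gamma_1\leq\cdots\leq\gamma_n$ be real numbers, and put
\[
B_d=\gamma_1\cdots\gamma_d,\qquad \sigma=\frac1{\gamma_1}+\cdots+\frac1{\gamma_n}.
\]
For every integer $m>1+\sigma$, at least one of the following holds.
\begin{enumerate}
\item The system $|mK_X|$ is nonempty, and it is birational if
\[
m>1+\frac2{\gamma_1}+\frac1{\gamma_2}+\cdots+\frac1{\gamma_n}.
\]
More generally, if $1\leq q\leq n$ and $m>1+\sigma+B_q^{-1/q}$, then some fibration with fibers of dimension less than $q$ factors through $\Phi_{|mK_X|}$.
\item There is a fibration of $X$ with $d\geq1$ such that
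\[
\mu(F)<B_d\qquad\mbox{and}\qquad \vol(F)\leq m^d\mu(F).
\]
\end{enumerate}
\end{theorem}

The fibrations can be taken invariant under all birational automorphisms of $X$. We deduce Theorem \ref{main} from Theorem \ref{adj} on adjoint systems, whose conditions for nonvanishing and for birationality are sharp for every rational choice of the $\gamma_i$. Section 6 also gives varieties of general type for which Theorem \ref{main} finds exactly the first birational pluricanonical system.

Equal $\gamma_i$ already replace the two constants of Theorem 1.1 by $n+3$ and $(n+3)^d$ (Remark \ref{equal}). If the $\gamma_i$ grow, the dimension disappears.

\begin{theorem}\label{free}
Put $b_d=2^{d+1}d!\,(1+\log d)^{2d}$. For a smooth projective variety $X$ of general type, of any dimension, at least one of the following holds.
\begin{enumerate}
\item The system $|mK_X|$ is birational for every $m\geq2$.
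\item There is a fibration of $X$ with $d\geq1$ and $\vol(F)<2^db_d$, such that some $|\alpha K_X|$ maps $F$ birationally onto a variety of degree less than $3^db_d$.
\end{enumerate}
\end{theorem}

A logarithmic factor is necessary here. The next theorem describes the admissible growth exactly.

\begin{theorem}\label{dc}
Let $0<\gamma_1\leq\gamma_2\leq\cdots$ be an infinite sequence, put $B_d=\gamma_1\cdots\gamma_d$, and fix $m\geq2$. The following are equivalent.
\begin{enumerate}
\item $\sum_i 1/\gamma_i<\infty$.
\item There is a constant $C>0$ such that every smooth projective variety $X$ of general type, of any dimension, for which $|mK_X|$ is not birational has a fibration with $d\geq1$ and $\vol(F)\leq C^dB_d$.
\end{enumerate}
\end{theorem}

By Carleman's inequality the first condition is equivalent to $\sum B_d^{-1/d}<\infty$. It is the Denjoy--Carleman condition from the theory of quasianalytic classes. In particular no bound of the form $C^dd!\,(1+\log d)^d$ is possible.

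Combining our estimates with an extension theorem of Chen and Liu \cite{cl}, we can also arrange that the fiber accounts for every failure of birationality. The bound is again independent of $\dim X$, but it is not explicit.

\begin{theorem}\label{lift}
There are constants $v_1,v_2,\ldots$ with the following property. Let $X$ be a smooth projective variety of general type such that $|mK_X|$ is not birational for some $m\geq2$. Then $X$ has a fibration with $d\geq1$ and $\vol(F)\leq v_d$ such that, for every $m\geq2$, the system $|mK_X|$ is birational if and only if the $m$-canonical system of a smooth model of $F$ is birational.
\end{theorem}

These theorems allow $F=X$, so they do not give an unconditional explicit bound for $m$. We do not claim that the factor $m^d$ in Theorem \ref{main} is optimal.

The closest earlier criterion with a separate bound in each dimension is that of Angehrn and Siu \cite{as}, in Koll\'ar's form \cite[Theorem 5.9]{ko}. It tests all subvarieties through the given points rather than fibers, and it requires $\sum 2^{1/d}d\,B_d^{-1/d}\leq m-1$. When $K_V$ is Cartier, Han \cite{han} proved birationality for $m\geq 1+\lceil C_0n+3\sqrt{2en}\,\rceil$, where $C_0=1.776\ldots$. In that case Theorem \ref{main} with $\gamma_i=1$ gives $m\geq n+3$.

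The difficulty is that log canonical centers normally move in a covering family, and turning such a family into a fibration costs a large factor. We avoid this by using all bases of a linear system at once. The smallest center through a general point then involves no choice of divisor, and for this reason the centers form a fibration. Iterating gives a stratification, whose thresholds we estimate by two monomial valuations.

Several ideas come from earlier work. Divisors attached to bases are due to Fujita and Odaka \cite{fo}, and we use bases compatible with two filtrations as Abban and Zhuang do \cite{az}. Lemma \ref{add} adapts a convexity argument of Xu and Zhuang \cite{xz}. Keeping account of the singularities produced at earlier steps goes back to Helmke \cite{he}. In Proposition \ref{second} we vary a valuation along its center and apply the Brunn--Minkowski inequality with a uniform Hilbert function estimate. This idea is taken from OpenAI's proof of Fujita's freeness conjecture \cite{oa}, although no result of that paper is used.

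\section{Preliminaries}

In Sections 2 and 3, $V$ is a normal projective variety of dimension $n\geq1$, embedded by the complete linear system of a very ample divisor $L$. For a subvariety $Z\subset V$, we write $R(Z)$ for its homogeneous coordinate ring and $I_Z\subset\cO_V$ for its ideal sheaf.

\subsection{Multiplier ideal sheaves and valuations}

Centers of valuations are taken to be closed subvarieties. For a smooth point $x\in V$, let $\Val_x$ be the set of valuations $b\ord_E$, where $b\in\Q_{>0}$ and $E$ is a prime divisor over $V$ whose center contains $x$, together with the trivial valuation. The log discrepancy is denoted by $A(v)$. The trivial valuation has center $V$ and $A=0$. Every valuation takes the value $\infty$ on the zero ideal.

A {\bf $\Q$-ideal} is a formal product $\fd=\prod\fa_\alpha^{c_\alpha}$ of nonzero ideal sheaves with $c_\alpha\in\Q_{\geq0}$. It is lc at $x$ if $v(\fd)\leq A(v)$ for all $v\in\Val_x$. In that case the nontrivial $v$ giving equality are its lc places, and their centers are its lc centers through $x$. It is klt at $x$ if the inequality is strict for all nontrivial $v$, or equivalently if the multiplier ideal $\cJ(\fd)$ is trivial at $x$.

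We say that $\fd$ has {\bf cost} $\sum c_\alpha k_\alpha$ if each $\fa_\alpha\otimes\cO_V(k_\alpha L)$ is globally generated. Suppose that $\fd$ has cost $\lambda$. Replace each $\fa_\alpha^{c_\alpha}$ by $c_\alpha$ times the average of many general members of the corresponding linear system. We get an effective divisor $\Delta\sim_\Q\lambda L$ with $v(\Delta)\geq v(\fd)$ for all $v$. By Bertini's theorem on a log resolution, $\Delta$ is lc (resp.\ klt) at every smooth point at which $\fd$ is. We call $\Delta$ a {\bf general divisor} of $\fd$.

\begin{theorem}\label{nadel}{\rm (Nadel vanishing, \cite[Theorem 9.4.8]{laz})}
Let $X$ be smooth and projective, $M$ an integral divisor, and $\Delta$ an effective $\Q$-divisor with $M-\Delta$ nef and big. Then $H^1(X,\cO_X(K_X+M)\otimes\cJ(\Delta))=0$.
\end{theorem}

\begin{theorem}\label{sum}{\rm (Summation formula, \cite{tg,jm})}
For nonzero ideals $\mathfrak b_1,\ldots,\mathfrak b_p$ on a smooth variety and $c>0$,
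\[
\cJ\bigl((\mathfrak b_1+\cdots+\mathfrak b_p)^c\bigr)=\sum_{\lambda_1+\cdots+\lambda_p=c,\ \lambda_\alpha\geq0}\cJ(\mathfrak b_1^{\lambda_1}\cdots\mathfrak b_p^{\lambda_p}).
\]
\end{theorem}

The next lemma is a substitute for the sum of two valuations.

\begin{lemma}\label{add}
Let $v,w\in\Val_x$, and let $\fa_1,\ldots,\fa_p\subset\cO_{V,x}$ be nonzero ideals. There is $u\in\Val_x$ such that
\[
A(u)\leq A(v)+A(w),\qquad u(\fa_\alpha)\geq v(\fa_\alpha)+w(\fa_\alpha)\quad\mbox{for all }\alpha.
\]
\end{lemma}

\pf Put $q_\alpha=v(\fa_\alpha)+w(\fa_\alpha)$ and $a=A(v)+A(w)$. Discard the ideals with $q_\alpha=0$. We may assume that some ideal remains and that $v,w$ are nontrivial. Choose an integer $N>0$ such that all $N/q_\alpha$ are integers, and put $\mathfrak c=\sum\fa_\alpha^{N/q_\alpha}$.

Suppose that $\mathfrak c^{a/N}$ is klt at $x$. By Theorem \ref{sum} there are $\lambda_\alpha\geq0$ with sum $a$ such that $\prod\fa_\alpha^{\lambda_\alpha/q_\alpha}$ is klt at $x$. Evaluating at $v$ and at $w$ and adding, we get $\sum\lambda_\alpha<a$, a contradiction.

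Hence there is a nontrivial $u\in\Val_x$ with $A(u)\leq(a/N)u(\mathfrak c)$. Rescale it so that $u(\mathfrak c)=N$.\QED

\subsection{Filtrations and lattice points}

A {\bf filtration} of a finite dimensional vector space $W$ is a function $\chi:W\setminus\{0\}\to\mathbf R_{\geq0}$ such that each $W^\lambda=\{\chi\geq\lambda\}\cup\{0\}$ is a subspace. Put $\Sigma(\chi)=\int_0^\infty\dim W^\lambda\,d\lambda$. Every basis $(s_\alpha)$ satisfies
\[
\sum_\alpha\chi(s_\alpha)\leq\Sigma(\chi).
\]
Equality holds exactly when the basis is {\bf compatible} with $\chi$, that is, when each $W^\lambda$ is spanned by part of it. Any two filtrations have a common compatible basis (\cite[Lemma 3.1]{az}).

Given a monomial order, the initial exponent of a nonzero power series is the least exponent occurring in it. By Gaussian elimination, a space of power series of dimension $h$ has exactly $h$ initial exponents.

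\begin{lemma}\label{simplex}
Let $\Gamma\subset\N^d$ have $h$ elements, and let $a_1,\ldots,a_d>0$. Then
\[
\sum_{u\in\Gamma}\langle a,u\rangle\geq\frac d{d+1}(d!\,a_1\cdots a_d)^{1/d}h^{1+1/d}-\frac h2\sum_i a_i.
\]
\end{lemma}

\pf The set $\Gamma+[0,1]^d$ has volume $h$. The integral of $\langle a,\cdot\rangle$ over it is the left side plus $\frac h2\sum a_i$. Among subsets of $\mathbf R_{\geq0}^d$ of volume $h$, this integral is least for the simplex $\langle a,u\rangle\leq\rho$ with $\rho^d=d!\,a_1\cdots a_dh$. There it equals $\frac d{d+1}\rho h$.\QED

\begin{lemma}\label{bm}
Let $1\leq d\leq n$, and for $u\in\N^n$ put $|u|_d=u_1+\cdots+u_d$. Regard $\N^d$ as $\N^d\times\{0\}\subset\N^n$. Let $C\subset\N^d$ be finite and nonempty. Suppose that finite sets $\Gamma_0,\ldots,\Gamma_p\subset\N^n$ satisfy
\[
\Gamma_a+C+\{0,1\}^d\subset\Gamma_{a+1}\qquad(0\leq a<p).
\]
Then
\[
\sum_{u\in\Gamma_p}|u|_d\geq d\,(d!\,\#C)^{1/d}\sum_{a=0}^{p-1}\#\Gamma_a-\frac d2\,\#\Gamma_p.
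\]
\end{lemma}

\pf Both sides are additive over the slices on which the last $n-d$ coordinates are fixed, so we may assume $n=d$. Put $h_a=\#\Gamma_a$ and $\kappa=(\#C)^{1/d}$. If $h_a>0$, the Brunn--Minkowski inequality for $\Gamma_a+[0,1]^d$ and $C+[0,1]^d$ gives $h_{a+1}^{1/d}\geq h_a^{1/d}+\kappa$. Therefore
\[
h_{a+1}^{1+1/d}\geq h_a^{1+1/d}+(d+1)\kappa h_a,
\]
and this also holds if $h_a=0$. Sum over $a$ and apply Lemma \ref{simplex} to $\Gamma_p$ with all weights $1$.\QED

\subsection{Volume of subvarieties}

\begin{lemma}\label{hilb}
Let $Z\subset V$ be a subvariety of dimension $d\geq1$ and degree at least $D$, where $D$ is a positive integer. Then $\dim R(Z)_k\geq D(k-D)^d/d!$ for all $k\geq D$.
\end{lemma}

\pf General linear forms $x_0,\ldots,x_d$ are algebraically independent in $R(Z)$, and a further general linear form $y$ has degree $\deg Z$ over $\mathbf C(x_0,\ldots,x_d)$. So the monomials $y^ix^u$ of degree $k$ with $i<D$ are linearly independent.\QED

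\begin{lemma}\label{vol}
Suppose that $V$ has canonical singularities and that $K_V$ is ample. Let $F$ be a general fiber of a fibration of $V$, with $d\geq1$.
\begin{enumerate}
\item We have $\vol(F)\geq K_V^d\cdot F$.
\item Let $\Delta\sim_\Q\lambda K_V$ be effective. Suppose that $(V,\Delta)$ is lc at the generic point of $F$ and has $F$ as an lc center. Then $\vol(F)\leq(1+\lambda)^dK_V^d\cdot F$.
\end{enumerate}
\end{lemma}

\pf Take a resolution $\pi:X\to V$ on which the fibration is a morphism. The canonical divisor of a general fiber is the restriction of $K_X$, and $K_X-\pi^*K_V$ is effective. This gives the first assertion.

For the second, let $D$ be the pullback of $K_V+\Delta$ to the normalization $F^\nu$. By adjunction for lc centers \cite[Theorem 1.2]{fh}, there is a projective resolution $p:F'\to F^\nu$ with
\[
p^*D\sim_\Q K_{F'}+B^+-B^-+P.
\]
Here $B^\pm\geq0$, the divisor $B^-$ is $p$-exceptional, and $P$ is nef. Hence $\vol(K_{F'})\leq\vol(p^*D+B^-)=D^d$.\QED

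\section{Stratification of varieties by bases of linear systems}

\subsection{Construction of the stratification}

Consider the following data.
\begin{itemize}
\item A nonempty open subset $U$ of the smooth locus of $V$.
\item For each $x\in U$, subvarieties
\[
V=Z_0(x)\supsetneq Z_1(x)\supsetneq\cdots\supsetneq Z_r(x)\ni x
\]
of dimensions $n=d_0>\cdots>d_r$, such that $Z_i(x)\cap U$ is the fiber through $x$ of a smooth morphism $f_i:U\to Y_i$.
\item Positive integers $k_i$ and positive rational numbers $c_i$ for $0\leq i<r$.
\end{itemize}
We always shrink $U$ so that the $Z_i(x)$ form a flat family, have a common Hilbert function $h_i$, and have homogeneous ideals generated in degrees at most some $\rho_i$.

Put $W_i(x)=R(Z_i(x))_{k_i}$ and $N_i=k_ih_i(k_i)$. For a nonzero homogeneous $s\in R(Z_i(x))$, let $\fa(s)\subset\cO_V$ be the ideal sheaf generated by $I_{Z_i(x)}$ and a lift of $s$. It does not depend on the lift. A basis $(s_\alpha)$ of $W_i(x)$ defines the $\Q$-ideal
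\[
\fd_i=\prod_\alpha\fa(s_\alpha)^{1/N_i}.
\]
A valuation $v\in\Val_x$ defines the filtration $\chi_{i,v}(s)=v(\fa(s))$ of $W_i(x)$. For $0\leq j\leq r$ we set
\[
\Psi_j^x(v)=A(v)-\sum_{i<j}\frac{c_i}{N_i}\Sigma(\chi_{i,v}).
\]
Thus $\Psi_j^x(v)$ is the minimum of $A(v)-v(\prod_{i<j}\fd_i^{c_i})$ over all choices of bases. For a given $v$, it depends on $x$ only through the $Z_i(x)$ with $i<j$.

\begin{definition}
These data form a {\bf stratification of length $r$} if the following hold for all $x\in U$ and $0\leq j\leq r$.
\begin{enumerate}
\item[{\rm (S1)}] $\Psi_j^x\geq0$ on $\Val_x$.
\item[{\rm (S2)}] The center of every zero of $\Psi_j^x$ contains $Z_j(x)$, and some zero has center $Z_j(x)$.
\end{enumerate}
\end{definition}

There is a stratification of length $0$, since the only zero of $A$ is the trivial valuation. Shrinking $U$ preserves the conditions.

\begin{proposition}\label{extend}
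Suppose that a stratification of length $r$ has $d_r>0$, and let $k_r$ be any positive integer. After shrinking $U$, it extends to a stratification of length $r+1$.
\end{proposition}

\pf {\bf Step 1: the number $c_r$.}
Let $T$ be the variety of pairs $(x,\mathbf b)$, where $x\in U$ and $\mathbf b$ is a choice of bases of $W_0(x),\ldots,W_r(x)$. For such a pair, $\mathfrak e=\prod_{i<r}\fd_i^{c_i}$ is lc at $x$ by (S1). Its lc places in $\Val_x$ are zeros of $\Psi_r^x$. By (S2) their centers contain $Z_r(x)$, so they take the value $0$ on $\fd_r$. Computing on a log resolution, we see that
\[
c(x,\mathbf b)=\sup\{c\mid\mathfrak e\,\fd_r^c\mbox{ is lc at }x\}
\]
is a positive rational number or $\infty$. It is finite if an element of the last basis vanishes at $x$. Such a basis exists because $d_r>0$.

The ideals $\fa(s_\alpha)$ form algebraic families over $T$. Resolve the generic member, spread the resolution out over an open subset of a finite cover, and repeat on the complement. In this way $T$ is covered by the images of finitely many varieties, over each of which there is a simultaneous log resolution. We may assume that its strata have irreducible fibers and that its multiplicities and discrepancies are constant. By Chevalley's theorem, conditions expressed by these numbers and by the incidence of points of $V$ with images of strata are constructible.

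In particular $c(x,\mathbf b)$ is a constructible function with finitely many values. The same is then true of $\min_{\mathbf b}c(x,\mathbf b)$. Shrink $U$ so that this minimum is a constant $c_r$. Then $\Psi^x_{r+1}\geq0$ for all $x\in U$. A divisor computing the minimum is a zero of $\Psi_{r+1}^x$ which is positive on $\fd_r$, so its center is a proper subvariety of $Z_r(x)$.

\medskip
\noindent{\bf Step 2: the smallest center.}
Let $v,w$ be nontrivial zeros of $\Psi^x_{r+1}$. For each $i\leq r$ choose a basis compatible with both $\chi_{i,v}$ and $\chi_{i,w}$. Apply Lemma \ref{add} to the ideals $\fa(s_\alpha)$ of these bases and to the ideals of the two centers. We obtain $u\in\Val_x$ with
\[
0\leq\Psi^x_{r+1}(u)\leq\Psi^x_{r+1}(v)+\Psi^x_{r+1}(w)=0,
\]
whose center lies in both centers. Hence there is a smallest one among the centers of zeros. Call it $Z_{r+1}(x)$. By Step 1, $Z_{r+1}(x)\subsetneq Z_r(x)$.

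\medskip
\noindent{\bf Step 3: the centers form a fibration.}
A point $y\in V$ lies outside $Z_{r+1}(x)$ exactly when, for some $\mathbf b$, an lc center of $\prod_{i\leq r}\fd_i^{c_i}$ through $x$ misses $y$. These centers are images of strata of the divisors of log discrepancy zero. So the set $\{(x,y)\mid y\in Z_{r+1}(x)\}$ is constructible by Step 1. Its fibers over $U$ are closed and irreducible. After shrinking $U$, it is closed in $U\times V$ and flat over $U$ with integral fibers. In particular $\dim Z_{r+1}(x)$ is constant.

Let $y\in Z_{r+1}(x)\cap U$. Then $Z_i(y)=Z_i(x)$ for $i\leq r$. A zero of $\Psi^x_{r+1}$ with center $Z_{r+1}(x)$ is therefore also a zero of $\Psi^y_{r+1}$. This gives $Z_{r+1}(y)\subset Z_{r+1}(x)$, and equality follows from the dimensions.

Consequently the fibers of the morphism $f_{r+1}:x\mapsto[Z_{r+1}(x)]$ to the Hilbert scheme are the sets $Z_{r+1}(x)\cap U$. After shrinking $U$ once more, $f_{r+1}$ is smooth onto its image.\QED

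\begin{remark}
{\rm Let $g$ be an automorphism of $V$ with $g^*L\sim L$. Induction on $j$, using (S2), shows that $gZ_j(x)=Z_j(gx)$ whenever $x,gx\in U$. If $V$ is the canonical model of $X$ and $L$ is a multiple of $K_V$, the fibrations $f_j$ are thus invariant under all birational automorphisms of $X$.}
\end{remark}

We shall need zeros whose value on a section of a stratum does not depend on the lift. When $x$ is fixed, we write $Z_i$, $W_i$, $I_i$, $\Psi_j$ for $Z_i(x)$, $W_i(x)$, $I_{Z_i(x)}$, $\Psi^x_j$.

\begin{lemma}\label{dom}
For $x\in U$ and $0\leq j\leq r$, there is a zero $v$ of $\Psi_j$ with center $Z_j$ such that
\begin{equation}\label{D}
\chi_{i,v}(s)<v(I_i)\qquad\mbox{for all }s\in W_i\setminus\{0\}
\end{equation}
and all $i<j$. If $j<r$, then $v$ is also a zero of $\Psi_{j+1}$, and {\rm(\ref{D})} holds for $i=j$ too.
\end{lemma}

\pf The last sentence holds because a valuation with center $Z_j$ has $\chi_{j,v}=0$ and $v(I_j)>0$. Note also that (\ref{D}) is automatic for $i=0$, since $I_0=0$.

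For $j=0$ take the trivial valuation. Suppose that $v$ has been found for some $j<r$, and let $w$ be a zero of $\Psi_{j+1}$ with center $Z_{j+1}$. For $i\leq j$ choose a basis $(s_{i\alpha})$ of $W_i$ compatible with $\chi_{i,v}$ and $\chi_{i,w}$. Apply Lemma \ref{add} to the ideals $\fa(s_{i\alpha})$ and $I_1,\ldots,I_{j+1}$. The resulting $u$ satisfies
\[
0\leq\Psi_{j+1}(u)\leq A(u)-\sum_{i\leq j}\frac{c_i}{N_i}\sum_\alpha\chi_{i,u}(s_{i\alpha})\leq\Psi_{j+1}(v)+\Psi_{j+1}(w)=0.
\]
All these inequalities are equalities. So $u$ is a zero, the bases are compatible with the $\chi_{i,u}$, and
\[
\chi_{i,u}(s_{i\alpha})=\chi_{i,v}(s_{i\alpha})+\chi_{i,w}(s_{i\alpha})<v(I_i)+w(I_i)\leq u(I_i).
\]
A filtration attains its maximum on any compatible basis, so $u$ satisfies (\ref{D}) for $i\leq j$. Finally $u(I_{j+1})>0$, and (S2) shows that the center of $u$ is $Z_{j+1}$.\QED

\subsection{Choice of the degrees}

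Fix rational numbers $0<\gamma_1\leq\cdots\leq\gamma_n$, and define $B_d$ and $\sigma$ as in Theorem \ref{main}. Note that $B_d^{1/d}$ is nondecreasing in $d$. Fix $0<\theta<1$, and choose a positive integer $l$ with $l-d-\lceil B_d\rceil\geq\theta l$ for $1\leq d\leq n$. By Lemma \ref{hilb}, every subvariety $Z$ of dimension $d\geq1$ and degree at least $B_d$ satisfies
\begin{equation}\label{H}
\bigl(d!\dim R(Z)_{l-d}\bigr)^{1/d}\geq\theta\,l\,B_d^{1/d}.
\end{equation}
It matters that $l$ is chosen before any stratum is constructed.

Start from length $0$. Suppose that length $i$ has been reached. If $d_i=0$, or if $d_i>0$ and $\deg Z_i(x)<B_{d_i}$, we stop. Otherwise write $e=d_i$ and $h=h_i$, and apply Proposition \ref{extend} with a multiple $k_i=k\geq\rho_i$ of $l$ such that
\begin{align}
\frac e{e+1}\Bigl(\frac{e!\,h(k)}{B_ek^e}\Bigr)^{1/e}-\frac\sigma{2k}&\geq\theta^2\frac e{e+1},\label{K1}\\
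\frac{\theta\,l}{kh(k)}\sum_{a=0}^{k/l-1}h(al)-\frac1{2\gamma_1k}&\geq\frac{\theta^2}{e+1},\label{K2}\\
1+\frac{\rho_i}k-\frac1{kh(k)}\sum_{a=0}^{k-1}h(a)&\leq\theta^{-1}\frac e{e+1}.\label{K3}
\end{align}
These hold for all large $k$. Indeed $h(k)\sim(\deg Z_i)k^e/e!$, so the left sides tend to
\[
\frac e{e+1}\Bigl(\frac{\deg Z_i}{B_e}\Bigr)^{1/e},\qquad\frac\theta{e+1},\qquad\frac e{e+1}
\]
respectively. The process stops at some length $r\leq n$. We use this stratification from now on.

\subsection{Estimates of the thresholds}

We split $c_i$ as $\frac{d_i}{d_i+1}c_i+\frac1{d_i+1}c_i$ and estimate the two parts separately.

\begin{proposition}\label{first}
We have
\[
\sum_{i<r}\frac{d_i}{d_i+1}c_i\leq\theta^{-2}\sigma.
\]
\end{proposition}

\pf Fix $x\in U$. The strata are smooth at $x$, so there are regular parameters $z_1,\ldots,z_n$ with $Z_i=\{z_{d_i+1}=\cdots=z_n=0\}$ near $x$ for all $i$. Let $w\in\Val_x$ be the monomial valuation with $w(z_p)=1/\gamma_p$. Then $A(w)=\sigma$.

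Trivialize $L$ near $x$. For $i<r$, let $\omega_i$ be the filtration of $W_i$ given by the monomial valuation on $Z_i$ with weights $1/\gamma_1,\ldots,1/\gamma_{d_i}$. Take the initial exponents of $W_i$ for a monomial order refining these weights. Lemma \ref{simplex} and (\ref{K1}) give
\begin{equation}\label{om}
\frac{\Sigma(\omega_i)}{N_i}\geq\theta^2\frac{d_i}{d_i+1}.
\end{equation}

Let $v$ be as in Lemma \ref{dom} with $j=r$. Choose a basis $(s_{i\alpha})$ of $W_i$ compatible with $\chi_{i,v}$ and $\omega_i$. The germ of $s_{i\alpha}$ lies in the ideal of $\cO_{Z_i,x}$ generated by the monomials of weight at least $\omega_i(s_{i\alpha})$. Hence it has a lift $g_{i\alpha}\in\cO_{V,x}$ with $w(g_{i\alpha})\geq\omega_i(s_{i\alpha})$. At $x$ we have $\fa(s_{i\alpha})=(g_{i\alpha})+I_i$, so also $v(g_{i\alpha})\geq\chi_{i,v}(s_{i\alpha})$.

By (\ref{D}), a large integer $M$ satisfies
\[
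Mv(I_i)\geq M\chi_{i,v}(s_{i\alpha})+\omega_i(s_{i\alpha})\qquad\mbox{for all }i,\alpha.
\]
Apply Lemma \ref{add} to $Mv$ and $w$, with the ideals $(g_{i\alpha})$ and the nonzero $I_i$. The resulting $u$ has $\chi_{i,u}(s_{i\alpha})\geq M\chi_{i,v}(s_{i\alpha})+\omega_i(s_{i\alpha})$. Therefore
\[
0\leq\Psi_r(u)\leq M\Psi_r(v)+\sigma-\sum_{i<r}\frac{c_i}{N_i}\Sigma(\omega_i).
\]
Since $\Psi_r(v)=0$, the assertion follows from (\ref{om}).\QED

\begin{proposition}\label{second}
For $0\leq j<r$ we have
\[
\sum_{i\leq j}\frac{c_i}{d_i+1}\leq\theta^{-2}B_{d_j}^{-1/d_j}.
\]
\end{proposition}

\pf Put $d=d_j$. Fix the strata $Z_0\supset\cdots\supset Z_j$ through some point of $U$, and take $v$ with center $Z_j$ as in Lemma \ref{dom}. It is a zero of $\Psi^x_{j+1}$ for every $x\in Z_j\cap U$.

\medskip
\noindent{\bf Step 1: a variation of $v$.}
Suppose first that $j>0$. Write $v=b\ord_E$, where $E$ is a prime divisor on a resolution $\phi:V'\to V$. Let $x'$ be a general point of $E$, and put $x=\phi(x')\in Z_j\cap U$. Then $E\to Z_j$ is smooth at $x'$, and no component of the relative canonical divisor other than $E$ contains $x'$. Choose regular parameters $z_1,\ldots,z_n$ at $x'$ such that $E=\{z_n=0\}$, and such that $z_1,\ldots,z_d$ are pullbacks of functions restricting to regular parameters of $Z_j$ at $x$.

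If $j=0$, take $V'=V$, $x'=x\in U$, $b=0$, and any regular parameters.

For rational $\varepsilon>0$, let $v_\varepsilon\in\Val_x$ be the monomial valuation which gives $z^u$ the weight $bu_n+\varepsilon|u|_d$. Then $v_\varepsilon\geq v$ on $\cO_{V,x}$, and
\[
A(v_\varepsilon)=A(v)+d\varepsilon.
\]

\noindent{\bf Step 2: initial exponents.}
Order $\N^n$ first by $bu_n$, then by $|u|_d$, and then lexicographically. For $0\neq g\in\cO_{V,x}$, let $\nu(g)$ be the initial exponent of $\phi^*g$ at $x'$. Then $v(g)=b\,\nu(g)_n$.

Fix $i\leq j$. Trivialize $L$ by a linear form not vanishing at $x$. This identifies $R(Z_i)_k$ with a subspace of $W_i$ for $k\leq k_i$. By (\ref{D}), every lift $g$ of a nonzero $s\in W_i$ has $v(g)=\chi_{i,v}(s)<v(I_i)$. Hence all lifts have the same initial exponent, which we denote by $\nu(s)$. Put
\[
\Gamma_{i,a}=\nu\bigl(R(Z_i)_{al}\setminus\{0\}\bigr)\qquad(0\leq a\leq k_i/l).
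\]
Lifting $R(Z_i)_{al}$ linearly to $\cO_{V,x}$ shows that $\#\Gamma_{i,a}=h_i(al)$.

Let $g$ be a form not vanishing identically on $Z_j$. Then $\nu(g)$ lies in $\N^d\times\{0\}$ and is the initial exponent of $g|_{Z_j}$ in the degree-lexicographic order. This is clear for $j=0$. For $j>0$ it holds because $\phi^*g|_E$ is the pullback of $g|_{Z_j}$, a nonzero series in $z_1,\ldots,z_d$ alone.

Let $C\subset\N^d$ be the set of initial exponents of $R(Z_j)_{l-d}$. Linear forms realize all $1$-jets of $Z_j$ at $x$, so products of $d$ linear forms realize all exponents in $\{0,1\}^d$. Multiplying forms, we obtain
\[
\Gamma_{i,a}+C+\{0,1\}^d\subset\Gamma_{i,a+1}\qquad(0\leq a<k_i/l).
\]
Since $j<r$, we have $\deg Z_j\geq B_d$, so (\ref{H}) applies to $\#C$. Write $\Gamma_i=\Gamma_{i,k_i/l}$. Lemma \ref{bm}, (\ref{K2}) and the inequality $B_d^{1/d}\geq\gamma_1$ give
\begin{equation}\label{tan}
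\frac1{N_i}\sum_{u\in\Gamma_i}|u|_d\geq\frac{\theta^2\,d\,B_d^{1/d}}{d_i+1}.
\end{equation}

\noindent{\bf Step 3: conclusion.}
Choose a basis $(s_{i\alpha})$ of $W_i$ with distinct initial exponents. It is compatible with $\chi_{i,v}$. For small $\varepsilon$, a fixed lift of $s_{i\alpha}$ has $v_\varepsilon$-value $\chi_{i,v}(s_{i\alpha})+\varepsilon|\nu(s_{i\alpha})|_d$. By (\ref{D}) this is less than $v(I_i)\leq v_\varepsilon(I_i)$ when $\varepsilon$ is small. Hence
\[
\Sigma(\chi_{i,v_\varepsilon})\geq\Sigma(\chi_{i,v})+\varepsilon\sum_{u\in\Gamma_i}|u|_d.
\]
By (S1) and (\ref{tan}),
\[
0\leq\Psi^x_{j+1}(v_\varepsilon)\leq\varepsilon d\Bigl(1-\theta^2B_d^{1/d}\sum_{i\leq j}\frac{c_i}{d_i+1}\Bigr).
\]
This is the required inequality.\QED

Each $\fd_i$ has cost $1$, because $k_i\geq\rho_i$. If only one point is concerned, the cost can be lowered.

\begin{lemma}\label{cheap}
Let $x\in U$, $v\in\Val_x$ and $i<r$. There is a basis of $W_i(x)$ compatible with $\chi_{i,v}$ such that $\fd_i$ agrees near $x$ with a $\Q$-ideal $\fd_i'$ of cost at most $\theta^{-1}d_i/(d_i+1)$.
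\end{lemma}

\pf Let $\xi$ be a linear form not vanishing at $x$. Choose a basis compatible with $\chi_{i,v}$ and with the filtration by the subspaces $\xi^aR(Z_i)_{k_i-a}$. Write its elements as $s_\alpha=\xi^{a_\alpha}s'_\alpha$ with $a_\alpha$ maximal. Then $\sum a_\alpha=\sum_{a=0}^{k_i-1}h_i(a)$.

The ideal $\fa(s'_\alpha)$ agrees with $\fa(s_\alpha)$ near $x$, and it is generated by forms of degree $k_i-a_\alpha+\rho_i$. By (\ref{K3}), $\fd_i'=\prod\fa(s'_\alpha)^{1/N_i}$ has the required cost.\QED

\section{Proof of Theorem \ref{main}}

We first prove the corresponding statement for adjoint systems.

\begin{theorem}\label{adj}
Let $V$ be a normal projective $n$-fold, $L$ an ample $\Q$-Cartier $\Q$-divisor, and $\pi:X\to V$ a projective resolution. Let $\gamma_i$, $B_d$, $\sigma$ be as in Theorem \ref{main}, and let $t>\sigma$ be rational. Let $M$ be an integral divisor on $X$ with $M\sim_\Q t\pi^*L+G$ for some $G\geq0$. Then at least one of the following holds.
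\begin{enumerate}
\item The system $|K_X+M|$ is nonempty. For every $q$ with $t>\sigma+B_q^{-1/q}$, some fibration with fibers of dimension less than $q$ factors through $\Phi_{|K_X+M|}$. In particular $|K_X+M|$ is birational if $t>\sigma+1/\gamma_1$.
\item There is a fibration of $V$ with $d\geq1$ and $L^d\cdot F<B_d$. If $d<n$, the general fiber $F$ is an lc center of an effective divisor $\Delta\sim_\Q\lambda L$ which is lc at the generic point of $F$, where
\[
\lambda<t\qquad\mbox{and}\qquad\lambda\leq2\sum_{e=d+1}^ne\,B_e^{-1/e}.
\]
\end{enumerate}
\end{theorem}

\pf The statement is unchanged when $(L,\gamma_i,t)$ is replaced by $(aL,a\gamma_i,t/a)$, so we may assume that $L$ is very ample. Decreasing the $\gamma_i$ slightly, we may assume that they are rational. Choose $\theta<1$ so close to $1$ that $\theta^{-3}\leq2$, that $\theta^{-3}\sigma<t$, and that $\theta^{-3}(\sigma+B_q^{-1/q})<t$ for all $q$ as in the first alternative.

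Take the stratification of Section 3.2. Shrink $U$ so that $\pi$ is an isomorphism over $U$ and $\pi^{-1}(U)$ misses $G$. For $x\in U$, let $v$ be a zero of $\Psi_r^x$ with center $Z_r(x)$, and take $\fd_i'$ as in Lemma \ref{cheap}. Then $\fd'=\prod_{i<r}(\fd'_i)^{c_i}$ is lc at $x$, and $v(\fd')=A(v)$. By Propositions \ref{first} and \ref{second}, its cost $\lambda$ satisfies
\begin{equation}\label{lam}
\lambda\leq\theta^{-1}\sum_{i<r}\frac{d_ic_i}{d_i+1}\leq\theta^{-3}\min\Bigl\{\sigma,\ \sum_{i<r}d_iB_{d_i}^{-1/d_i}\Bigr\}.
\end{equation}

\noindent{\bf Case 1: $d_r>0$.}
The construction stopped because $\deg Z_r(x)<B_{d_r}$. The second alternative holds for $f_r$: if $r>0$, take for $\Delta$ a general divisor of $\fd'$ and use (\ref{lam}).

\medskip
\noindent{\bf Case 2: $d_r=0$.}
Now $v$ has center $\{x\}$. Let $q$ be as in the first alternative, and let $p$ be the first index with $d_p<q$. Let $y\in U$ satisfy $f_p(y)\neq f_p(x)$. We construct a section of $K_X+M$ which vanishes at $y$ but not at $x$.

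Let $j$ be the last index with $Z_j(x)=Z_j(y)$. Then $j<p$, so $d_j\geq q$. The subvariety $Z'=Z_{j+1}(y)$ does not contain $x$. Let $w$ be a zero of $\Psi_{j+1}^y$ with center $Z'$. For $i\leq j$ we have $W_i(x)=W_i(y)$, and we define $\fd_i$ by a basis compatible with both $\chi_{i,v}$ and $\chi_{i,w}$. Put
\[
\fd=\prod_{i\leq j}\fd_i^{c_i}\cdot\prod_{j<i<r}(\fd_i')^{c_i}.
\]
Then $\fd$ is lc at $x$, $v(\fd)=A(v)$, and $w(\fd)\geq A(w)$. By Propositions \ref{first} and \ref{second}, its cost is at most
\[
\sum_{i\leq j}\frac{c_i}{d_i+1}+\theta^{-1}\sum_{i<r}\frac{d_ic_i}{d_i+1}\leq\theta^{-3}\bigl(B_q^{-1/q}+\sigma\bigr)<t.
\]

For rational $0<\delta\ll\eta\ll1$, the $\Q$-ideal $\fd^{1-\delta}(\mathfrak m_xI_{Z'})^\eta$ still has cost $\lambda'<t$. It is klt on a punctured neighborhood of $x$. The valuations $v$ and $w$ show that it is not klt at $x$ or at $y$.

Let $\Delta$ be a general divisor of this $\Q$-ideal, and let $S$ be the subscheme defined by $\cJ(\pi^*\Delta+G)$. Then $S$ contains $y$ and has $x$ as an isolated point. The divisor $M-\pi^*\Delta-G\sim_\Q(t-\lambda')\pi^*L$ is nef and big. By Theorem \ref{nadel}, every section of $K_X+M$ over $S$ extends to $X$. Extending one which generates at $x$ and is zero on the rest of $S$, we get the desired section.

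The same argument with $(\fd')^{1-\delta}\mathfrak m_x^\eta$ uses only $t>\sigma$, by (\ref{lam}). It shows that $|K_X+M|$ has no base point in $U$.

Thus $\Phi_{|K_X+M|}$ is a morphism on $U$, and $f_p$ is constant on its fibers. In characteristic zero it follows that $f_p$ factors rationally through $\Phi_{|K_X+M|}$. For $q=1$ the map $f_p$ is birational, and hence so is $\Phi_{|K_X+M|}$.\QED

To prove Theorem \ref{main}, we may assume that $X$ has a birational morphism $\pi$ to its canonical model $V$. Apply Theorem \ref{adj} with
\[
L=K_V,\qquad t=m-1,\qquad M=(m-1)K_X.
\]
This is possible because $K_X-\pi^*K_V\geq0$. In the second alternative, Lemma \ref{vol} gives $\vol(F)\leq m^d\mu(F)$ if $d<n$, while $\vol(F)=\mu(F)$ if $d=n$.\QED

\section{Proof of Theorem \ref{free}}

Suppose that the first alternative fails. Let $m\geq2$ be the largest integer for which $|mK_X|$ is not birational, and put $\alpha=m+1$. Write $H_i=1+\frac12+\cdots+\frac1i$, and set
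\[
\gamma_1=\frac4{m-1},\qquad\gamma_i=\frac{2iH_{i-1}H_i}{m-1}\quad(i\geq2).
\]
This sequence is increasing. Since $1/(iH_{i-1}H_i)=1/H_{i-1}-1/H_i$, we have
\[
\sigma+\frac1{\gamma_1}=(m-1)\Bigl(1-\frac1{2H_n}\Bigr)<m-1.
\]
Also $H_d\leq1+\log d$, so $B_d\leq b_d/(m-1)^d$. Theorem \ref{main} therefore gives a fibration with $d\geq1$ and
\[
\mu(F)<\frac{b_d}{(m-1)^d},\qquad\vol(F)<\Bigl(\frac m{m-1}\Bigr)^db_d\leq2^db_d.
\]

The map $\Phi_{|\alpha K_X|}$ is birational, so it is birational on a general fiber. Take a resolution $\pi$ of $V$ on which the moving part $P$ of the $\alpha$-canonical system is free, and let $F'$ be the strict transform of $F$. Then $\alpha\pi^*K_V-P$ is $\Q$-linearly equivalent to a fixed effective divisor, which does not contain $F'$. Both $P$ and $\pi^*K_V$ are nef. Hence
\begin{equation}\label{deg}
\deg\Phi_{|\alpha K_X|}(F)=P^d\cdot F'\leq(m+1)^d\mu(F).
\end{equation}
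The right side is less than $3^db_d$.\QED

\begin{remark}\label{equal}
{\rm Suppose that $m\geq n+3$ in this proof. Then the constant sequence $\gamma_i=(n+3)/(m+1)$ also satisfies $\sigma+1/\gamma_1<m-1$. By (\ref{deg}) we obtain a fibration with $\deg\Phi_{|\alpha K_X|}(F)<(n+3)^d$.}
\end{remark}

\section{Proof of Theorem \ref{dc}}

\subsection{Weighted projective spaces}

Let $a_1\geq\cdots\geq a_n$ be positive integers with greatest common divisor $1$, and put $P=\mathbf P(a_1,\ldots,a_n,1)$. Let $x_1,\ldots,x_n$ be the coordinates of the chart $\mathbf A^n$ on which the last homogeneous coordinate is nonzero.

Let $Z$ be a $d$-dimensional subvariety meeting this chart. Some $d$ coordinates $x_i$ $(i\in I)$ are algebraically independent on $Z$. For any such $I$, counting the monomials of bounded weight in them gives
\begin{equation}\label{wps}
\cO_P(1)^d\cdot Z\geq\prod_{i\in I}\frac1{a_i}\geq\frac1{a_1\cdots a_d}.
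\end{equation}

This shows that Theorem \ref{adj} is sharp. Given rational $\gamma_i$, write $\gamma_i=k/a_i$ with $k\in\Q_{>0}$ and $a_i$ as above. Let $D\in|\cO_P(1)|$ be the complement of the chart, and take $V=P$, $L=kD$ and $M=\lceil t\pi^*L\rceil$. By (\ref{wps}), the second alternative never holds.
\begin{itemize}
\item If $t=\sigma$, then $\pi_*(K_X+M)\sim-D$. So $|K_X+M|$ is empty.
\item If $t=\sigma+1/\gamma_1$, then $\pi_*(K_X+M)\sim(a_1-1)D$. No section involves $x_1$, so $|K_X+M|$ is not birational.
\end{itemize}

\subsection{Double covers}

Fix $m\geq2$. Let $2\leq\beta_1\leq\cdots\leq\beta_{n+1}$ be powers of $2$ such that
\begin{equation}\label{egypt}
\frac1{\beta_1}+\cdots+\frac1{\beta_{n+1}}=m.
\end{equation}
Put $a_i=\beta_{n+1}/\beta_i$. The sum $a_1+\cdots+a_{n+1}=m\beta_{n+1}$ is even and $a_{n+1}=1$, so $a_n=1$. Let $P$ be as above. Then $Q=\cO_P(\beta_{n+1})$ is an ample, globally generated line bundle, and $K_P=-mQ$.

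Let $\varpi:V\to P$ be the double cover branched along a general $R\in|2(m+1)Q|$. The pair $(P,\frac12R)$ is klt, so $V$ is klt. Moreover $K_V=\varpi^*Q$ is Cartier and ample. Hence $V$ has canonical singularities, and it is the canonical model of any resolution $X$.

\begin{lemma}\label{ex}
The system $|kK_X|$ is not birational for $1\leq k\leq m$. Every fibration of $X$ with $d\geq1$ satisfies
\[
\vol(F)\geq\mu(F)\geq\beta_1\cdots\beta_d.
\]
If $\beta_2\geq2\beta_1$, then $\mu(F)\geq2\beta_1\cdots\beta_d$.
\end{lemma}

\pf We have $H^0(V,kK_V)=H^0(P,kQ)\oplus H^0(P,(k-m-1)Q)$. For $k\leq m$ the second summand is zero, so the map factors through $\varpi$. The displayed inequalities follow from Lemma \ref{vol} and from (\ref{wps}) applied to $Z=\varpi(F)$.

Suppose that $\beta_2\geq2\beta_1$. If $d$ of the coordinates $x_2,\ldots,x_n$ are algebraically independent on $Z$, then (\ref{wps}) gives $\mu(F)\geq\beta_2\cdots\beta_{d+1}\geq2\beta_1\cdots\beta_d$.

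Otherwise $Z\cap\mathbf A^n$ is a union of lines parallel to the $x_1$-axis. On a general such line of $\mathbf A^n$, the equation of $R$ is nonconstant with simple roots. Since $Z$ passes through a general point, this equation is not a square in the function field of $Z$. So $F\to Z$ has degree $2$, which gives the factor $2$ again.\QED

\begin{remark}
{\rm Suppose that $\beta_2\geq2\beta_1$, and take $(\gamma_i)=(2\beta_1,\beta_2,\ldots,\beta_n)$. Then $\sigma+1/\gamma_1=m-1/\beta_{n+1}$, and the second alternative of Theorem \ref{main} does not occur. The theorem shows that $|kK_X|$ is birational for $k\geq m+1$. By Lemma \ref{ex} this is the exact range.}
\end{remark}

\subsection{Completion of the proof}

Suppose that $\sum1/\gamma_i$ converges. Choose $c>1/\gamma_1+\sum_{i=1}^\infty1/\gamma_i$, and apply Theorem \ref{main} to the numbers $c\gamma_i$. This gives the second condition of Theorem \ref{dc} with $C=mc$.

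Suppose that the series diverges, and let $C>0$. Let $\beta_i$ be the least number among $2,4,8,\ldots$ that exceeds $C\gamma_i$. The $\beta_i$ are nondecreasing and $\beta_i\leq\max\{2,2C\gamma_i\}$, so $\sum1/\beta_i$ diverges. Each partial sum of this series is an integral multiple of the next term. The partial sums therefore cannot jump over an integer, and (\ref{egypt}) holds for some $n$.

By Lemma \ref{ex} there is an $n$-fold $X$ of general type such that $|mK_X|$ is not birational and every fibration with $d\geq1$ has $\vol(F)>C^dB_d$. So the second condition fails.\QED

For $\gamma_i=i(1+\log i)$ the series diverges. Since $(1+\log d)/(1+\log i)\leq d/i$ for $i\leq d$, we have $B_d\geq\exp(-d)\,d!\,(1+\log d)^d$. This proves the assertion made after Theorem \ref{dc}.

\section{Proof of Theorem \ref{lift}}

The $d$-folds of general type with volume at most a given number are birationally bounded (\cite[Corollary 1.2]{hm}). For these families the extension theorem of Chen and Liu reads as follows.

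\begin{theorem}\label{chenliu}{\rm (\cite[Theorem 1.5]{cl})}
Given $d\geq1$ and $v>0$, there is $\tau>0$, depending only on $d$ and $v$, with the following property. Let $X\to Y$ be a surjective morphism of smooth projective varieties with connected fibers, where $X$ is of general type and $\dim Y>0$. Suppose that the general fiber has dimension $d$ and volume at most $v$. Suppose also that it is an irreducible component of the non-klt locus of an effective divisor $\Delta\sim_\Q\lambda K_X$ with $0<\lambda<\tau$. Then
\[
H^0(X,mK_X)\to H^0(F_1,mK_{F_1})\oplus H^0(F_2,mK_{F_2})
\]
is surjective for all $m\geq2$ and any two distinct general fibers $F_1,F_2$.
\end{theorem}

We choose $\gamma_1\leq\gamma_2\leq\cdots$ recursively. Once $\gamma_1,\ldots,\gamma_d$ are chosen, put $v_d=2^dB_d$, and let $\tau_d$ be the constant of Theorem \ref{chenliu} for $(d,v_d)$. Take $\gamma_e\geq2^{e+1}$ so large that
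\[
e\,B_e^{-1/e}\leq2^{-e-1}\tau_d\qquad\mbox{for all }1\leq d<e.
\]
Then $\sigma+1/\gamma_1<1$ in every dimension.

Let $m_0\geq2$ be such that $|m_0K_X|$ is not birational. Apply Theorem \ref{adj} on the canonical model $V$, with $L=K_V$, $t=1$ and $M=(m_0-1)K_X$. The second alternative must hold, and Lemma \ref{vol} gives $\vol(F)\leq v_d$. If $d=n$ there is nothing more to prove.

If $d<n$, then $F$ is an lc center of some $\Delta\sim_\Q\lambda K_V$ with $\lambda\leq\tau_d/2$. For $0<\delta\ll\eta\ll1$, replace $\Delta$ by the sum of $(1-\delta)\Delta$ and a general divisor of $I_F^\eta$. Then $F$ is an irreducible component of the non-klt locus, and the new $\lambda$ is still less than $\tau_d$.

Take a resolution $\pi:X'\to V$ on which the fibration is a morphism to a smooth projective variety. Theorem \ref{chenliu} applies to
\[
\pi^*\Delta+\lambda(K_{X'}-\pi^*K_V)\sim_\Q\lambda K_{X'}.
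\]
Suppose that $m\geq2$ and that the $m$-canonical system of the general fiber is birational. Then $|mK_{X'}|$ separates distinct general fibers and is birational on each, so it is birational. The converse follows by restriction to a general fiber.\QED

\end{document}
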